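\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{pr}{Proposition}[section]
\newtheorem{co}[pr]{Corollary}
\newtheorem{te}[pr]{Theorem}
\newtheorem{lm}[pr]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[pr]{Example}
\newtheorem{que}[pr]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathcal C}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Simple commutative algebras and moderate growth]{Simple commutative
algebras in braided tensor categories of moderate growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a simple commutative ind-algebra in a braided tensor category of
moderate growth. We prove that every local $A$-module is flat, and that the
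finitely generated ones have finite length and admit duals. This settles the
question of Coulembier, Etingof and Ostrik whether simple commutative algebras
in symmetric tensor categories are exact: the answer is yes under moderate
growth, and no in general. As an application, a coquasitriangular Hopf algebra
is faithfully flat over each of its Hopf subalgebras, and it is finitely
generated if it is noetherian.
\end{abstract}
\maketitle

\section{Introduction and Preliminaries}

If an affine group scheme acts on a commutative algebra $A$ and leaves no
proper non-zero ideal invariant, then all equivariant $A$-modules are flat.
This form of homogeneity makes sense in any braided tensor category $\C$. A
commutative algebra $A\neq 0$ in the ind-completion $\Ind\C$ is {\it simple} if
its only ideals are $0$ and $A$, and it is {\it exact} if the tensor product
over $A$ is exact. Exactness is what is needed to obtain a new tensor category
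from the $A$-modules.

\medbreak
In their study of incompressible categories, Coulembier, Etingof and Ostrik
asked whether a simple commutative ind-algebra in a symmetric tensor category
is exact \cite[Question 6.1.4]{ceo}. The braided version of the problem arises
for extensions of vertex operator algebras. There the relevant modules are the
{\it local} ones, and one wants to know that they have duals; see
\cite{ko,sy,cmsy}.

The strongest general result that we know is due to Coulembier, Stroi\'nski and
Zorman \cite{csz}: a simple algebra in a {\it finite} tensor category is exact.
It extends a theorem of Skryabin on Hopf module algebras \cite{sk1}, and it
answers the question for finite symmetric categories. Its proof depends on
projective generators. In another direction, Etingof and Penneys \cite{ep}
obtain duals from a bound on growth, in semisimple braided categories.

\medbreak
We say that $\C$ has {\it moderate growth} if, for each object $X$, the length
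of $X^{\otimes n}$ is bounded by an exponential function of $n$. This holds for
finite tensor categories and for finite dimensional comodules over any Hopf
algebra. Our main result is the following.

\begin{te}\label{A}
Let $\C$ be a braided tensor category of moderate growth over a field $k$, and
let $A$ be a simple commutative algebra in $\Ind\C$.
\begin{enumerate}
\item Every local $A$-module is flat, on either side.
\item Every finitely generated local $A$-module has finite length, and has a
dual which is again local and finitely generated.
\item The finitely generated local $A$-modules form a braided tensor category
of moderate growth over the field $\Hom(\one,A)$.
\end{enumerate}
\end{te}

The category $\C$ need not be finite or semisimple, or have projective objects
or a fiber functor. The algebra $A$ need not have finite length or be finitely
generated. When $\C$ is symmetric all modules are local, and we get

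\begin{co}\label{B}
In a symmetric tensor category of moderate growth, every simple commutative
ind-algebra is exact.
\end{co}

The growth hypothesis cannot be omitted, by Example \ref{counter}. When $\C$ is
not symmetric we do not prove that non-local modules are flat. For algebras in
finite categories this is part of \cite{csz}.

\medbreak
Theorem \ref{A} bears on an older problem. Montgomery asked whether a Hopf
algebra is faithfully flat over its Hopf subalgebras
\cite[Question 3.5.4]{mo}. This fails in general \cite{sch}. It holds for
commutative Hopf algebras \cite{ta}, finite dimensional ones \cite{nz},
cosemisimple ones \cite{ch}, and residually finite dimensional noetherian ones
\cite{sk2}, among other classes. We extend the commutative case to its braided
analogue, with no finiteness assumption.

\begin{te}\label{C}
Let $H$ be a coquasitriangular Hopf algebra and $K$ a Hopf subalgebra. Then
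$H/K$ is a projective left and right $K$-module. In particular, $H$ is a
projective generator, and is faithfully flat, over $K$ on both sides.
\end{te}

It follows that a noetherian coquasitriangular Hopf algebra is finitely
generated (Corollary \ref{affine}). For commutative Hopf algebras this is
Molnar's theorem \cite{mol}. Wu and Zhang asked whether it holds for all Hopf
algebras \cite{wz}.

\medbreak
Our strategy has a parallel in the paper \cite{ad} of Andruskiewitsch and
D\u asc\u alescu. They note that a finite coradical filtration has a last
layer, and that this layer supplies a non-zero rational functional. On a Hopf
algebra, a single such functional already forces Frobenius duality. They also
read finiteness properties from the associated graded object.

We need no theorem of \cite{ad}, but our steps are loosely analogous. Moderate growth
shows that the $n!$ permutation braids can stay independent on the powers of a
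module only up to a top degree. That degree supplies a non-zero functional,
which plays the role of the integral. Since $A$ is simple, this one functional
yields a dual basis (Section \ref{top}). A finitely generated local module then
has a finite filtration with flat layers, and duality passes from the layers to
the module (Section \ref{filt}).

Several ingredients have known origins. The identity in the top degree is
a braided form of Cramer's rule. Comparing $n!$ with an exponential is Regev's
method for finding polynomial identities \cite{re}. In symmetric categories,
relations among permutations bound the length of an object by the work of
Deligne \cite{de1}. The use of lifts of permutations to the braid group is from
\cite{ep}.

\medbreak
We now fix notation; see \cite{egno} for background. A tensor category is a
$k$-linear rigid abelian monoidal category, with objects of finite length,
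finite dimensional Hom spaces and $\End(\one)=k$. From now on $\C$ is such a
category, with braiding $c$, and $A$ is a simple commutative algebra in
$\Ind\C$, with multiplication $\mu$. We write $M$ for ${\rm id}_M$ and omit
associativity constraints.

Except in Section \ref{examples}, $\C$ has moderate growth. Since
$\dim\Hom(\one,Z)$ is at most the length of $Z$, duality gives for each
$X\in\C$ a constant $C_X\geq1$ such that
\begin{equation}\label{growth}
\dim\End(X^{\otimes n})\leq C_X^{\,n}\qquad (n\geq 0).
\end{equation}

Let $\D$ be the category of right $A$-modules in $\Ind\C$. A module $(M,\rho)$
carries two left actions,
$$\lambda=\rho\, c_{M,A}^{-1},\qquad \lambda'=\rho\, c_{A,M},$$
and it is {\it local} if they coincide. We always regard $M$ as a bimodule by
means of $\lambda$. We write $\odot$ for $\otimes_A$, and $M^n$, $f^n$ for
$\odot$-powers. The following facts are standard \cite{pa,ko}.

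\begin{enumerate}
\item[(a)] $\D$ is a Grothendieck category. It is a monoidal subcategory of the
category of bimodules, and $\odot$ preserves colimits. The unit object $A$ is
simple.
\item[(b)] The functor $F(X)=X\otimes A$ is monoidal. By a {\it free} module we
mean $F(X)$ with $X\in\C$. Free modules are finitely presented generators of
$\D$. For all $X\in\Ind\C$ we have $F(X)\odot N\simeq X\otimes N$ and
$N\odot F(X)\simeq N\otimes X$, so both functors are exact in $N$.
\item[(c)] Under these identifications $c_{X,N}$ is an isomorphism of modules
$\sigma_{F(X),N}:F(X)\odot N\to N\odot F(X)$, natural in $N\in\D$. Moreover
$\sigma_{F(X),F(Y)}=F(c_{X,Y})$.
\item[(d)] Local modules are closed under submodules, quotients, direct sums
and $\odot$. They form a braided category, with braiding induced by $c$.
\end{enumerate}

A module is finitely generated if it is a quotient of a free module, and
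finitely presented if it is the cokernel of a map of free modules. We call $M$
{\it flat} if $-\odot M$ is exact. A {\it dual} of $M$ is a module $M^\vee$ with
maps $\eps:M\odot M^\vee\to A$ and $\eta:A\to M^\vee\odot M$ satisfying the
triangle identities. Free modules have free duals on both sides.

Simplicity of $A$ enters through the following remark. If $P$ is free and
$\delta:U\to P$ is non-zero, then
\begin{equation}\label{epi}
\eps(\delta\odot P^\vee):U\odot P^\vee\longrightarrow A
\quad\text{is an epimorphism},
\end{equation}
because it is non-zero.

\section{The top degree and the associated functional}\label{top}

Let $B_n$ be the braid group, with generators $s_1,\dots,s_{n-1}$. It acts on
$P^n$ when $P$ is free, by (c), and on $W^n$ when $W$ is local, by (d). We first
compare the two actions.

\begin{lm}\label{compat}
Let $f$ be a morphism from a free module to a local module, or from a local
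module to a free module. Then $f^n$ commutes with the actions of $B_n$.
\end{lm}

\begin{proof}
Let $M,N\in\D$ and let $p:N\otimes M\to N\odot M$ be the projection. Naturality
of $c$ and the equality $\lambda_Mc_{M,A}=\rho_M$ give
$$p\,c_{M,N}(M\otimes\rho_N)=p\,(N\otimes\rho_M)(c_{M,N}\otimes A).$$
Composing with $M\otimes c_{A,N}$, we get
$$p\,c_{M,N}(M\otimes\lambda'_N)=p\,c_{M,N}(\rho_M\otimes N).$$
So if $N$ is local, $c_{M,N}$ induces a module map
$\sigma_{M,N}:M\odot N\to N\odot M$, natural in $M\in\D$. It is the map in (c)
when $M$ is free, and the braiding in (d) when $M$ is local.

Let $P$ be free and $W$ local. Then $\sigma_{P,-}$ and $\sigma_{-,W}$ are natural
on all of $\D$. For $f:W\to P$ this gives
$$\sigma_{P,P}(f\odot f)=(f\odot P)\,\sigma_{P,W}\,(f\odot W)
=(f\odot f)\,\sigma_{W,W}.$$
For $f:P\to W$ it gives
$$\sigma_{W,W}(f\odot f)=(W\odot f)\,\sigma_{P,W}\,(P\odot f)
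=(f\odot f)\,\sigma_{P,P}.\qedhere$$
\end{proof}

Write $b\mapsto 1\otimes b$ for the map $kB_n\to kB_{n+1}$ that sends $s_i$ to
$s_{i+1}$. Put $\gamma_0=1$ and $\gamma_j=s_1\cdots s_j$. On powers of a free
module $P$, the braid $\gamma_j$ acts by $\sigma_{P^j,P}$ on the first $j+1$
factors. The braid relations give
\begin{equation}\label{braid}
\gamma_j\gamma_i^{-1}=(1\otimes\gamma_i^{-1})\gamma_j\qquad(i<j).
\end{equation}
Define subsets $\B_n\subset B_n$ by $\B_1=\{1\}$ and
$$\B_{n+1}=\{(1\otimes\beta)\gamma_j:\ \beta\in\B_n,\ 0\leq j\leq n\}.$$
The set $\B_n$ maps bijectively onto the symmetric group, so it has $n!$
elements. For $X\in\C$, let $m(X)$ be the least $m$ such that $\B_m$ acts on
$X^{\otimes m}$ by linearly dependent operators. It exists by \eqref{growth}.

\begin{lm}\label{cramer}
Let $P=F(X)$ and let $\iota:W\to P$ be a non-zero morphism. Assume that $W$ is
local, or that $\iota$ is the identity of $P$. Then there are $n\geq1$ and
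$b_0,\dots,b_n\in kB_n$ such that
$$b_0\,\iota^n\neq0,\qquad
\sum_{j=0}^n(1\otimes b_j)\,\gamma_j\,\iota^{n+1}=0.$$
\end{lm}

\begin{proof}
The maps $\beta\iota^r$, $\beta\in\B_r$, are linearly independent for $r=1$ and
dependent for $r=m(X)$. So there is $n\geq1$ such that they are independent for
$r=n$ and dependent for $r=n+1$. This $n$ is the top degree. A non-trivial
relation in degree $n+1$ has the form
$$\sum_{j=0}^n(1\otimes a_j)\,\gamma_j\,\iota^{n+1}=0,$$
where the $a_j$ lie in the span of $\B_n$ and are not all zero. Let $i$ be the
least index with $a_i\neq0$. Then $a_i\iota^n\neq0$ by the choice of $n$.

Compose the relation on the right with the automorphism $\gamma_i^{-1}$ of
$W^{n+1}$. In both cases $\iota^{n+1}$ commutes with braids, by Lemma
\ref{compat}. Hence \eqref{braid} gives
$$(1\otimes a_i)\,\iota^{n+1}
+\sum_{j>i}(1\otimes a_j\gamma_i^{-1})\,\gamma_j\,\iota^{n+1}=0.$$
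Take $b_0=a_i$, $b_j=0$ for $1\leq j\leq i$, and $b_j=a_j\gamma_i^{-1}$ for
$j>i$.
\end{proof}

The terms with $j\geq1$ have a common property. Let $\iota:W\to P$ be any
morphism to a free module, and let $b_1,\dots,b_n\in kB_n$. Define
$\tau:P\odot W^n\to W\odot P^n$ by
$$\tau=\sum_{j=1}^n(W\odot b_j)\,(\sigma_{P^j,W}\odot P^{n-j})\,
(P\odot\iota^{j-1}\odot W\odot\iota^{n-j}).$$
Naturality of $\sigma_{P^j,-}$ shows that
\begin{equation}\label{tau}
(\iota\odot P^n)\,\tau=\sum_{j=1}^n(1\otimes b_j)\,\gamma_j\,(P\odot\iota^n).
\end{equation}

Our first use of Lemma \ref{cramer} is the counterpart of
\cite[Theorem 1.2]{ad}. It does not require locality.

\begin{pr}\label{functional}
Every non-zero finitely generated module admits a non-zero morphism to a free
module.
\end{pr}

\begin{proof}
Call a morphism $g:U\to P$, with $P$ free, {\it dense} if $\phi g\neq0$ for
every non-zero morphism $\phi$ from $P$ to a free module. We claim that if
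$g:U\to P$ and $g':U'\to P'$ are dense, then so is $g\odot g'$.

Let $\phi:P\odot P'\to Q$ satisfy $\phi(g\odot g')=0$, with $Q$ free. Let
$h:V\to U'$ be a morphism with $V$ free. By duality, $\phi(P\odot g'h)$
corresponds to a map from $P$ to a free module which kills $g$. So it is zero.
Since free modules generate $\D$, we get $\phi(P\odot g')=0$. By duality again,
$\phi$ corresponds to a map from $P'$ to a free module which kills $g'$. Thus
$\phi=0$, as claimed.

Now let $0\to W\xrightarrow{\iota}P\xrightarrow{\pi}M\to0$ be exact, with $P$
free and non-zero. Suppose that $M$ has no non-zero morphism to a free module.
Then $\iota$ is dense, and so are its powers. Apply Lemma \ref{cramer} to the
identity of $P$. We obtain $b_0,\dots,b_n$ such that $b_0\neq0$ on $P^n$ and
$\sum_j(1\otimes b_j)\gamma_j=0$ on $P^{n+1}$. By density,
$\delta=b_0\iota^n$ is non-zero. By \eqref{tau},
$$P\odot\delta=-(\iota\odot P^n)\,\tau,$$
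so $\pi\odot\delta=0$. Let $e$ be the epimorphism onto $A$ attached to $\delta$
in \eqref{epi}. Then $\pi\odot e$ is an epimorphism onto $M$, and it is zero.
Hence $M=0$.
\end{proof}

The second use of Lemma \ref{cramer} provides the dual basis.

\begin{pr}\label{sub}
A local submodule of a free module is flat and finitely presented.
\end{pr}

\begin{proof}
Let $\iota:W\to P$ be the inclusion, with $W\neq0$. Take $b_0,\dots,b_n$ as in
Lemma \ref{cramer}, and put $\delta=b_0\iota^n\neq0$. By \eqref{tau},
$$\iota\odot\delta=-(\iota\odot P^n)\,\tau\,(\iota\odot W^n).$$
The map $\iota\odot P^n$ is a monomorphism by (b). Therefore
$$W\odot\delta=-\tau\,(\iota\odot W^n).$$
Let $Q=(P^n)^\vee$. By \eqref{epi}, there are a free module $V$ and a map
$h:V\to W^n\odot Q$ such that $e=\eps(\delta\odot Q)h$ is non-zero. Then
$e:V\to A$ is an epimorphism. The map
$t=-(W\odot\eps)(\tau\odot Q)(P\odot h)$ from $P\odot V$ to $W$ satisfies
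\begin{equation}\label{split}
t\,(\iota\odot V)=W\odot e.
\end{equation}

Let $N\in\D$, and let $\kappa:U\to N\odot W$ be the kernel of $N\odot\iota$. By
\eqref{split},
$$\kappa\,(U\odot e)=(N\odot t)\bigl((N\odot\iota)\kappa\odot V\bigr)=0.$$
Since $U\odot e$ is an epimorphism, $U=0$. Thus $N\odot W$ embeds in
$N\odot P$, naturally in $N$. As $P$ is flat, so is $W$.

By \eqref{split}, $t$ is an epimorphism. Consider the map of free modules
$$u=\iota t\odot V-P\odot V\odot e:\ P\odot V\odot V\longrightarrow P\odot V.$$
We have $tu=0$ by \eqref{split}. If $\nu$ is the inclusion of $\ker t$, then
$u(\nu\odot V)=-\nu\odot e$, and this map has image $\ker t$. Hence $W$ is the
cokernel of $u$.
\end{proof}

\section{Finite filtrations of a local module}\label{filt}

We begin with the passage from the layers of a filtration to the whole module.

\begin{lm}\label{ext}
An extension of flat modules is flat.
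\end{lm}

\begin{proof}
Let $0\to M'\to M\to M''\to0$ be exact, with $M'$ and $M''$ flat. For $N\in\D$,
let $N_1$ be the kernel of the action map $N_0=N\otimes A\to N$. The functor
$N_0\odot-$ is exact by (b), and $N_1\odot M''\to N_0\odot M''$ is a
monomorphism. The snake lemma shows that $N\odot M'\to N\odot M$ is a
monomorphism. So the given sequence remains exact after applying any $N\odot-$.
The five lemma now shows that $-\odot M$ preserves monomorphisms.
\end{proof}

The next lemma bounds the number of layers by looking at the associated graded
module.

\begin{lm}\label{bound}
Let $M$ be a local quotient of $F(X)$, and let
$0=M_0\subset M_1\subset\dots\subset M_r=M$ be submodules. If all the quotients
$T_i=M_i/M_{i-1}$ are non-zero and flat, then $r<m(X)$.
\end{lm}

\begin{proof}
Suppose that $r\geq m=m(X)$. By Lemma \ref{ext} we may merge layers and assume
that $r=m$. The same lemma shows that each $M/M_i$ is flat. We work in the
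braided category of local modules, where tensoring with a flat module is exact
on both sides.

First, $U\odot T\neq0$ if $U$ and $T$ are non-zero local modules and $U$ is
flat. Indeed, let $T'$ be a non-zero finitely generated submodule of $T$.
Proposition \ref{functional} and \eqref{epi} give an epimorphism
$T'\odot Q\to A$. So $U\odot T'\neq0$, and this module embeds in $U\odot T$. It
follows that the product of $T_1,\dots,T_m$, in any order, is non-zero.

There is a non-trivial relation $\sum_{\beta\in\B_m}x_\beta\beta=0$ on
$X^{\otimes m}$, with $x_\beta\in k$. It holds on $F(X)^m$, and hence on $M^m$ by
Lemma \ref{compat}. Choose $\beta$ with $x_\beta\neq0$. Let $a_l$ be the position
that $\beta$ carries to position $l$, and consider the natural maps
$$M_1\odot\dots\odot M_m\xrightarrow{\ i\ }M^m\xrightarrow{\ p\ }
(M/M_{a_1-1})\odot\dots\odot(M/M_{a_m-1}).$$
If $\beta'\in\B_m$ is different from $\beta$, then for some $l$ it carries a
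position smaller than $a_l$ to position $l$. By naturality of the braiding,
$p\beta'i=0$.

On the other hand, $p\beta i$ is an isomorphism followed by the product of the
maps
$$M_{a_l}\twoheadrightarrow T_{a_l}\hookrightarrow M/M_{a_l-1},
\qquad 1\leq l\leq m.$$
The product of the epimorphisms is an epimorphism. The product of the
monomorphisms is a monomorphism, because their sources and targets are flat. So
the image of $p\beta i$ is $T_{a_1}\odot\dots\odot T_{a_m}\neq0$. This
contradicts $x_\beta\,p\beta i=0$.
\end{proof}

The last lemma is of a familiar kind; compare \cite{ko,sy}. It does not use the
growth hypothesis.

\begin{lm}\label{dual}
A flat and finitely presented module $M$ has a dual $M^\vee$, which is a
submodule of a free module. If $M$ is local, then so is $M^\vee$.
\end{lm}

\begin{proof}
Let $Q\xrightarrow{f}P\xrightarrow{\pi}M\to0$ be a presentation by free modules,
and let $\kappa:M^\vee\to P^\vee$ be the kernel of $f^\vee$. The map
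$\eps_P(P\odot\kappa)$ kills $f\odot M^\vee$. So it equals
$\eps(\pi\odot M^\vee)$ for some $\eps:M\odot M^\vee\to A$. By flatness,
$\kappa\odot M$ is the kernel of $f^\vee\odot M$. So
$(P^\vee\odot\pi)\eta_P=(\kappa\odot M)\eta$ for some
$\eta:A\to M^\vee\odot M$. The triangle identities for $P$ give
$$(\eps\odot M)(M\odot\eta)\,\pi=\pi,\qquad
\kappa\,(M^\vee\odot\eps)(\eta\odot M^\vee)=\kappa.$$
Cancelling $\pi$ and $\kappa$, we obtain the triangle identities for $M$.

Assume that $M$ is local. Write $N=M^\vee$, and let $\omega:M\otimes N\to A$ be
the map in $\Ind\C$ induced by $\eps$. It is right $A$-linear and $A$ is
commutative, so
$$\omega(M\otimes\lambda'_N)(c_{A,M}\otimes N)=\mu(A\otimes\omega)
=\omega(M\otimes\lambda_N)(c_{M,A}^{-1}\otimes N).$$
Since $\omega$ is balanced and $M$ is local, the right hand side equals
$$\omega(\lambda_M\otimes N)=\omega(\lambda'_M\otimes N)
=\omega(M\otimes\lambda_N)(c_{A,M}\otimes N).$$
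Hence $g=\lambda'_N-\lambda_N$ satisfies $\omega(M\otimes g)=0$. The module map
$\tilde g:(A\otimes N)\otimes A\to N$ that extends $g$ then satisfies
$\eps(M\odot\tilde g)=0$. By duality $\tilde g=0$, so $g=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $M$ be a local quotient of $F(X)$. We construct finitely generated
submodules $M=M^{(0)}\supset M^{(1)}\supset\cdots$ as follows. If
$M^{(i)}\neq0$, Proposition \ref{functional} gives a non-zero map from $M^{(i)}$
to a free module. Let $M^{(i+1)}$ be its kernel. The image $M^{(i)}/M^{(i+1)}$ is
local, so it is flat and finitely presented by Proposition \ref{sub}. In
particular $M^{(i+1)}$ is finitely generated.

By Lemma \ref{bound}, applied to $M/M^{(r)}$, the construction stops after fewer
than $m(X)$ steps. So $M$ is an iterated extension of flat, finitely presented
modules. It is therefore finitely presented, and it is flat by Lemma \ref{ext}.
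By Lemma \ref{dual} it has a local dual. This dual is finitely generated by
Proposition \ref{sub}. Since local modules form a braided category, it is a dual
on both sides. Hence $M\odot-$ and $-\odot M$ are both exact.

Every local module is the directed union of its finitely generated submodules,
so (1) follows. Lemma \ref{bound} now applies to every strictly increasing chain
of submodules of $M$. Thus $M$ has length less than $m(X)$, and (2) is proved.

By (2), the finitely generated local modules form a rigid braided abelian
category whose objects have finite length. Its unit object is simple, with field
of endomorphisms $L=\Hom(\one,A)$. By rigidity, the Hom spaces are finite
dimensional over $L$. Finally, $M^n$ is a quotient of $F(X^{\otimes n})$. If
$m\geq3C_X^{\,n}$, then
$$\dim\End(X^{\otimes nm})\leq C_X^{\,nm}\leq(m/3)^m<m!.$$
So the length of $M^n$ is less than $m(X^{\otimes n})\leq3C_X^{\,n}+1$. This
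proves (3).
\end{proof}

Corollary \ref{B} is the symmetric case of part (1).

\section{Hopf subalgebras of a coquasitriangular Hopf algebra}\label{hopf}

Let $H$ be a coquasitriangular Hopf algebra. Thus $H$ has a convolution
invertible bilinear form $r$, with inverse $\bar r$, such that
\begin{gather}
r(ab,d)=r(a,d_1)r(b,d_2),\qquad r(a,bd)=r(a_1,d)r(a_2,b),\notag\\
r(a_1,b_1)\,a_2b_2=b_1a_1\,r(a_2,b_2).\label{cqt}
\end{gather}
We use Sweedler's notation, with the summation sign omitted. By \cite{doi}, the
antipode $S$ is bijective, and $S^2(a)=u(a_1)a_2u^{-1}(a_3)$ for a convolution
invertible $u\in H^*$. In particular $S^2$ preserves every subcoalgebra.

In general $H$ is not a commutative algebra in its category of right comodules.
It becomes one when both coactions are used.

\begin{proof}[Proof of Theorem \ref{C}]
Let $\C$ be the category of finite dimensional $H$-bicomodules. It is a tensor
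category of moderate growth, and $\Ind\C$ is the category of all bicomodules.
The form $r$ gives a braiding on right comodules, and $\bar r$ gives one on left
comodules. Together they give the braiding
$$c(x\otimes y)=\bar r(x_{-1},y_{-1})\,y_0\otimes x_0\,r(x_1,y_1)$$
on $\C$. By \eqref{cqt},
$$\bar r(a_1,b_1)\,b_2a_2\,r(a_3,b_3)=ab\qquad(a,b\in H).$$
So $H$ is a commutative algebra in $\Ind\C$, and $K$ is a subalgebra.

The algebra $K$ is simple in $\Ind\C$. Indeed, a non-zero ideal $I$ satisfies
$\Delta(I)\subset I\otimes K$, so it contains an element $a$ with counit $1$.
Then $1=a_1S(a_2)\in I$.

Because $H$ is commutative in $\Ind\C$, it is a local $K$-module, and the left
action $\lambda$ is left multiplication. Choose a continuous well ordered chain
of submodules $(M_\alpha)$ of $H$ in $\D$, starting at $K$ and with union $H$,
such that each $M_{\alpha+1}/M_\alpha$ is finitely generated. These quotients are
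local. By Theorem \ref{A} they have duals on both sides.

The forgetful functor from $\D$ to ordinary $K$-bimodules is monoidal, so it
preserves duals. A bimodule with duals on both sides is finitely generated and
projective as a left module and as a right module. Hence, on either side, each
inclusion $M_\alpha\subset M_{\alpha+1}$ splits, and
$$H\simeq K\oplus\bigoplus_\alpha M_{\alpha+1}/M_\alpha.$$
All the assertions follow.
\end{proof}

\section{Some applications}\label{appl}

\begin{co}\label{affine}
A noetherian coquasitriangular Hopf algebra $H$ is finitely generated as an
algebra.
\end{co}

\begin{proof}
Let $K$ be a Hopf subalgebra, with augmentation ideal $K^+$. Faithful flatness
shows that $K$ consists of the $h\in H$ with $h\otimes1=1\otimes h$ in
$H\otimes_KH$. The map $x\otimes y\mapsto xy_1\otimes\overline{y_2}$ is a
bijection from $H\otimes_KH$ to $H\otimes H/K^+H$. Therefore
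$$K=\{h\in H:\ h_1\otimes\overline{h_2}=h\otimes\overline1\},$$
and $K$ is determined by the right ideal $K^+H$. So Hopf subalgebras satisfy the
ascending chain condition.

If $C$ is a finite dimensional subcoalgebra, then $S^2(C)=C$. Hence $C+S(C)$
generates, as an algebra, a Hopf subalgebra. These Hopf subalgebras form a
directed family with union $H$, so one of them equals $H$.
\end{proof}

For the next statement let $k$ be algebraically closed. A tensor functor is
{\it surjective} if every object of its target is a subquotient of an object in
its image. A symmetric tensor category is {\it incompressible} if every
surjective symmetric tensor functor out of it is an equivalence \cite{ceo}.

\begin{co}
Let $\C$ be an incompressible symmetric tensor category of moderate growth. If
$A$ is a simple commutative algebra in $\Ind\C$ with $\Hom(\one,A)=k$, then
$A=\one$.
\end{co}

\begin{proof}
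By Theorem \ref{A}, the finitely generated $A$-modules form a symmetric tensor
category over $k$. The functor $F$ to this category is surjective, so it is an
equivalence. Thus $\Hom(X,\one)\to\Hom(F(X),A)=\Hom(X,A)$ is bijective for all
$X\in\C$.
\end{proof}

\section{An example without moderate growth}\label{examples}

We finish with a simple commutative algebra that is not exact. The obstruction,
a nilpotent endomorphism with non-zero trace, was used by Deligne to exhibit a
rigid category with no abelian envelope \cite[\S5.8]{de2}.

\begin{ex}\label{counter}
Let $k=\mathbb C$, let $t\notin\mathbb Z$, and let $\C$ be Deligne's category
${\rm Rep}(GL_t)$, with generating object $X$. It is a semisimple symmetric
tensor category. The space of morphisms between two tensor products of copies of
$X$ and $X^*$ has a basis of oriented matchings \cite[\S10]{de2}.

Let $R={\rm Sym}(X^*\otimes X)$, let $f$ be the universal endomorphism of the
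$R$-module $X\otimes R$, and put $p_i=\tr(f^i)$. The description of the morphisms
shows that $\Hom(\one,R)$ is the polynomial ring $k[p_1,p_2,\dots]$. It also shows
that the powers of $f$ span $\End_R(X\otimes R)$ over this ring.

Let $J$ be the ideal generated by the image of the map $X^*\otimes X\to R$ that
corresponds to $f^2$. Since $\C$ is semisimple, $\Hom(\one,J)$ consists of the
elements $\tr(f^2g)$ with $g\in\End_R(X\otimes R)$. So it is the ideal
$(p_2,p_3,\dots)$. For $I=J+(p_1-1)R$, semisimplicity gives
$$\Hom(\one,I)=(p_1-1,p_2,p_3,\dots).$$
Thus $I\neq R$. By Zorn's lemma, $R/I$ has a simple quotient $A$. Over $A$, the
endomorphism $f$ of $F(X)$ satisfies $f^2=0$ and $\tr f=1$.

Let $\pi:F(X)\to M$ be the cokernel of $f$. Since $f^2=0$, we can write $f=g\pi$
with $g:M\to F(X)$. Then $\pi g\pi=\pi f=0$, so $\pi g=0$. If $M$ were flat, it
would have a dual by Lemma \ref{dual}. We would then get
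$$1=\tr(g\pi)=\tr(\pi g)=0.$$
Hence $M$ is not flat, and $A$ is not exact.
\end{ex}

Proposition \ref{functional} holds for all modules, but Proposition \ref{sub} and
Lemma \ref{bound} use locality in an essential way. This leaves the following
question open.

\begin{que}
Under the hypotheses of Theorem \ref{A}, is every $A$-module flat, whether local
or not?
\end{que}

\end{document}
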